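\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defx}[thmx]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Mult}{\mathcal{M}}
\newcommand{\Bd}{\mathcal{B}}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\CAR}{\mathrm{M}_{2^\infty}}
\DeclareMathOperator{\Ad}{Ad}
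\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Nuclear $\Cstar$-algebras and flows on the CAR algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a separable $\Cstar$-algebra is nuclear if and only if its stabilization is a quotient of the crossed product of the CAR algebra by a flow. Thus every separable nuclear $\Cstar$-algebra can be built from $\C$ using only stable isomorphism, one inductive limit, one crossed product by $\R$, and one quotient. In the unital case the flow can be chosen periodic, and the algebra itself is a quotient of the fixed point algebra. The proof dilates completely positive approximations to a commuting, asymptotically central sequence of projections in the CAR algebra. The ground algebras of such sequences turn out to be exactly the unital NF algebras of Blackadar and Kirchberg. As a consequence, the UCT problem is equivalent to its special case for fixed point algebras of circle actions on the CAR algebra. Our construction assumes neither simplicity, regularity, quasidiagonality, nor the UCT.
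\end{abstract}

\maketitle

\section*{Introduction}

Nuclearity is preserved by inductive limits, quotients, stable isomorphism, and crossed products by amenable groups. Many familiar $\Cstar$-algebras are known to be nuclear because they are assembled from matrix algebras by these operations. It is natural to ask whether every nuclear $\Cstar$-algebra arises this way. For von Neumann algebras, Connes' theorem \cite{Con76} says that increasing unions of finite-dimensional algebras already account for all injective algebras with separable predual. For groups the answer is negative, since there are amenable groups which are not elementary amenable \cite{Gri84}.

For $\Cstar$-algebras, inductive limits alone produce only the AF algebras. What one has in general are the completely positive contractive (c.p.c.)\ approximations of \cite{CE78,Kir77}, and these can be organized into inductive systems with c.p.c.\ connecting maps. The NF systems of Blackadar and Kirchberg \cite{BK97} describe the separable nuclear quasidiagonal $\Cstar$-algebras. The $\mathrm{CPC}^*$-systems of Courtney and Winter \cite{CW23} and the $\Cstar$-encoding systems of Courtney \cite{Cou23} describe all separable nuclear $\Cstar$-algebras. The cost of this generality is that the connecting maps are no longer multiplicative, and the product on the limit has to be reconstructed afterwards.

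In this article we keep $^*$-homomorphisms throughout. We even fix the inductive limit, namely the CAR algebra $\CAR$, and store all the information about a given nuclear $\Cstar$-algebra in a flow, i.e., a point-norm continuous action of $\R$ (Theorem~\ref{thm: flow}).

\begin{thmx}\label{A}
A separable $\Cstar$-algebra $A$ is nuclear if and only if there is a flow $\alpha$ on $\CAR$ such that $A\otimes\K$ is a quotient of $\CAR\rtimes_\alpha\R$.
\end{thmx}

\noindent This answers the opening question (Corollary~\ref{cor: elementary}).

\begin{corx}\label{B}
The separable nuclear $\Cstar$-algebras form the smallest class of separable $\Cstar$-algebras which contains $\C$ and is closed under stable isomorphism, countable inductive limits, crossed products by $\R$, and quotients.
\end{corx}

When $A$ is unital, the flow can be taken periodic and no stabilization is needed. In fact the circle can be replaced by any infinite compact metrizable abelian group, though not by a finite group (Theorem~\ref{thm: compact} and Remarks~\ref{rmk: sharp}).

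\begin{thmx}\label{C}
Let $G$ be an infinite compact metrizable abelian group. The following are equivalent for a unital separable $\Cstar$-algebra $A$.
\begin{enumerate}
\item $A$ is nuclear.
\item $A$ is a quotient of the fixed point algebra $\CAR^{\gamma}$ for some action $\gamma$ of $G$ on $\CAR$.
\item $A\otimes\K$ is a quotient of $\CAR\rtimes_\gamma G$ for some action $\gamma$ of $G$ on $\CAR$.
\end{enumerate}
\end{thmx}

The actions all come from the following notion.

\begin{defx}\label{D}
A \emph{commuting chain} in a unital $\Cstar$-algebra $B$ is a sequence $(p_n)_{n\geq1}$ of pairwise commuting projections such that $\sum_n\|[p_n,x]\|<\infty$ for all $x$ in a dense subset of $B$. Its \emph{ground algebra} is the quotient of $B\cap\{p_n\mid n\geq 1\}'$ by the closed ideal generated by the projections $1-p_n$.
\end{defx}

\noindent One may think of the $1-p_n$ as the terms of a Hamiltonian on a spin chain, and of the ground algebra as the observables on the states where all terms vanish. Quasidiagonality decides whether a nuclear $\Cstar$-algebra is itself a ground algebra, or merely a quotient of one (Theorem~\ref{thm: NF}).

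\begin{thmx}\label{E}
A unital separable $\Cstar$-algebra is nuclear and quasidiagonal if and only if it is isomorphic to the ground algebra of a commuting chain in $\CAR$.
\end{thmx}

Apart from the passage to arbitrary quotients, every operation in Corollary~\ref{B} preserves the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS87} for nuclear $\Cstar$-algebras. Whether all separable nuclear $\Cstar$-algebras satisfy the UCT is \cite[Problem II]{STW25}. We do not solve that problem, but Theorem~\ref{E} locates it inside the CAR algebra (Corollary~\ref{cor: UCT}).

\begin{corx}\label{F}
All separable nuclear $\Cstar$-algebras satisfy the UCT if and only if $\CAR^\gamma$ satisfies the UCT for every circle action $\gamma$ on $\CAR$.
\end{corx}

The closest predecessor of Theorem~\ref{C} is Kirchberg's theorem \cite{Kir95} (see also \cite{Was94}) that the separable exact $\Cstar$-algebras are the quotients of $\Cstar$-subalgebras of $\CAR$. For a unital nuclear algebra, Kirchberg's subalgebra can be taken to be the normalizer of a hereditary subalgebra. The idea of dilating c.p.c.\ approximations into a UHF algebra belongs to that circle of results. Passing to subalgebras does not preserve nuclearity, however, and so they do not give Corollary~\ref{B}. What is new here is that the dilation can be made local: it is cut out by projections which are asymptotically central and commute exactly, and which therefore generate a group action. These projections are modelled on the parent Hamiltonians of finitely correlated states \cite{FNW92}, with $A$ playing the role of the auxiliary matrix algebra.

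Fixed point algebras of compact group actions on UHF algebras have been known not to be AF in general since \cite{Bla90,EK91}; see \cite{Kis01} for periodic flows. Thomsen \cite{Tho21} realized the state space of every unital AF algebra as the set of ground states of a generalized gauge action on a UHF algebra. Theorem~\ref{C} says that, at the level of quotients, nuclearity is the only restriction on such fixed point algebras. Corollary~\ref{F} should be compared with Kirchberg's reduction of the UCT problem to circle actions on general nuclear algebras \cite[23.15.12]{Bla98}, and with the reductions of Barlak and Szab\'o to finite group actions on $\mathcal O_2$ and on the Razak--Jacelon algebra \cite{BS17,BS20}. Those reductions pass through $KK$-equivalences, whereas Theorems~\ref{A}, \ref{C} and~\ref{E} recover the algebra up to (stable) isomorphism.

\section{Preliminaries}\label{sect: prelim}

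We write $\K$ for the compact operators on $\ell^2(\N)$ and $\Mult(D)$ for the multiplier algebra of $D$. Group actions are point-norm continuous. \emph{Throughout, $B$ is a fixed infinite-dimensional UHF algebra.} All results are proved for $B$, and those in the introduction are the case $B=\CAR$.

We use nuclearity only through the following theorem.

\begin{theorem}[{\cite{CE78,Kir77}, \cite[Theorem 5.2.2]{BK97}}]\label{thm: cpap}
Let $A$ be a separable nuclear $\Cstar$-algebra, $\mathcal F\subset A$ finite, and $\varepsilon>0$. There are c.p.c.\ maps $A\xrightarrow{\psi}\M_l\xrightarrow{\varphi}A$ with $\|\varphi(\psi(a))-a\|<\varepsilon$ for $a\in\mathcal F$. If $A$ is quasidiagonal, one can also arrange $\|\psi(ab)-\psi(a)\psi(b)\|<\varepsilon$ for $a,b\in\mathcal F$.
\end{theorem}

Let $A$ be unital and $H$ a finite-dimensional Hilbert space. Then $H\otimes A$ is a Hilbert $A$-module whose algebra of adjointable operators is $\Bd(H)\otimes A$, and $x\in\Bd(H)$ acts on it as $x\otimes 1$. We suppress amplifications in two ways. A c.p.c.\ map $\sigma\colon A\to\M_d$ also denotes the c.p.c.\ map
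\[
\mathrm{id}\otimes\sigma\colon \Bd(H)\otimes A\to\Bd(H)\otimes\M_d,
\]
which is a $\Bd(H)$-bimodule map. A column $v\in\C^d\otimes A$ with $v^*v=1$ also denotes the isometry
\[
1\otimes v\colon H\otimes A\to H\otimes\C^d\otimes A,
\]
which intertwines the actions of $\Bd(H)$.

The next lemma is the standard Stinespring form of Theorem~\ref{thm: cpap}.

\begin{lemma}\label{lem: column}
Let $A$ be unital, separable and nuclear, $H$ a finite-dimensional Hilbert space, $Y\subset\Bd(H)\otimes A$ finite, and $\eta>0$. There are $k\geq1$, a c.p.c.\ map $\sigma\colon A\to\M_k$, and $v\in\C^k\otimes A$ with $v^*v=1$ such that
\[
\|\sigma(y)v-vy\|\leq\eta\quad\text{for all }y\in Y.
\]
If $A$ is quasidiagonal, one can also arrange $\|\sigma(y)^2-\sigma(y^2)\|\leq\eta$ for all $y\in Y$.
\end{lemma}

\begin{proof}
By passing to matrix entries, it suffices to make $\|\sigma(a)v-va\|$, and in the quasidiagonal case $\|\sigma(ab)-\sigma(a)\sigma(b)\|$, arbitrarily small for $a,b$ in a given finite subset of $A$. Take $\psi$ and $\varphi$ from Theorem~\ref{thm: cpap} for a finite set containing $1$ and the elements $a,a^*,a^*a$. Since $\varphi(\psi(1))\leq\varphi(1)\leq1$, the element $\varphi(1)$ is close to $1$. After conjugating by $\varphi(1)^{-1/2}$, we may assume $\varphi$ is unital.

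The matrix $[\varphi(e_{ij})]\in\M_l(A)$ is positive, so $\varphi(e_{ij})=\sum_r c_{ri}^*c_{rj}$ for some $c_{ri}\in A$. With $(e_i)_i$ the standard basis of $\C^l$, set
\[
v\coloneqq\sum_{i,r}e_i\otimes e_r\otimes c_{ri}\in\C^l\otimes\C^l\otimes A,\qquad \sigma\coloneqq\psi\otimes1_l .
\]
Then $v^*(x\otimes1\otimes 1)v=\varphi(x)$ for $x\in\M_l$, and in particular $v^*v=1$. By the Kadison--Schwarz inequality,
\[
(\sigma(a)v-va)^*(\sigma(a)v-va)\leq\varphi\psi(a^*a)-\varphi\psi(a^*)a-a^*\varphi\psi(a)+a^*a,
\]
and the right-hand side is as small as we wish. Finally, $\sigma$ is as multiplicative as $\psi$.
\end{proof}

In Section~\ref{sect: flow} we need bounded perturbations of flows \cite[Section 5.4.1]{BR97}. Let $\alpha$ be a flow on $B$ and $b=b^*\in B$. There is a norm continuous path of unitaries $(\Gamma_t)_t$ in $B$ such that $\alpha^b_t\coloneqq\Ad\Gamma_t\circ\alpha_t$ is a flow whose generator is that of $\alpha$ plus $i[b,\cdot\,]$. If $(\pi,V)$ is a covariant representation for $\alpha$ with $V_t=e^{itL}$, then $V^b_t\coloneqq\pi(\Gamma_t)V_t=e^{it(L+\pi(b))}$, and $(\pi,V^b)$ is covariant for $\alpha^b$. Duhamel's formula gives, for $x\in B$ and any bounded operator $y$,
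\begin{equation}\label{eq: Duhamel}
\begin{aligned}
\|\alpha^b_t(x)-\alpha_t(x)\|&\leq|t|\sup_{|s|\leq|t|}\|[b,\alpha_s(x)]\|,\\
\|(V^b_t-V_t)y\|&\leq|t|\sup_{|s|\leq|t|}\|\pi(b)V_sy\|.
\end{aligned}
\end{equation}

\section{Dilating c.p.c.\ approximations to a commuting chain}\label{sect: dilation}

We build the chain one projection at a time. At each stage the newest projection $f$ still has coefficients in $A$. The following lemma replaces $f$ by a scalar matrix $p$, at the price of a new projection $ww^*$ with coefficients in $A$. The latter lives almost entirely on a new tensor factor.

\begin{lemma}\label{lem: step}
Let $A$ be unital, separable and nuclear, and $H$ a finite-dimensional Hilbert space. Let $f\in\Bd(H)\otimes A$ be a projection, and let $q_1,\dots,q_r\in\Bd(H)$ be projections commuting with $f$. Let $Y\subset\Bd(H)\otimes A$ be a finite set of contractions and $0<\delta<1$. For every sufficiently large $d$ there are a c.p.c.\ map $\sigma\colon A\to\M_d$, a column $v\in\C^d\otimes A$ with $v^*v=1$, an adjointable isometry $w\colon H\otimes A\to H\otimes\C^d\otimes A$, and a projection $p\in\Bd(H)\otimes\M_d$ such that:
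\begin{enumerate}
\item $\|w-v\|\leq\delta$, and the last entry of $v$ is zero;
\item $pw=wf$, and $[p,q_i]=0$ and $q_iw=wq_i$ for all $i$;
\item $\|\sigma(y)w-wy\|\leq\delta$ for all $y\in Y$;
\item if $x\in\Bd(H)$ commutes with a projection $f'\in\Bd(H)\otimes A$, then
\[
\|[p,x]\|\leq\big(2\delta+6\|f-f'\|^{1/2}\big)\|x\|.
\]
\end{enumerate}
If $A$ is quasidiagonal, one can also arrange
\begin{enumerate}[resume]
\item $\|p-\sigma(f)\|\leq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that $\beta\coloneqq3\eta+\sqrt{3\eta}$ satisfies $5\beta\leq\delta$. Apply Lemma~\ref{lem: column} to $Y\cup\{f\}$ and $\eta$ to get $k$, $\sigma$ and $v$. Given $d>2k$, write $\C^d=\C^k\oplus\C^k\oplus\C^{d-2k}$, and regard $\sigma$ and $v$ as taking values in the first summand.

The positive contraction $h\coloneqq\sigma(f)\in\Bd(H)\otimes\M_k$ commutes with each $q_i$, by the bimodule property. Let $p$ be its Halmos dilation,
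\begin{equation}\label{eq: Halmos}
p\coloneqq\begin{pmatrix}h&(h-h^2)^{1/2}&0\\(h-h^2)^{1/2}&1-h&0\\0&0&0\end{pmatrix}.
\end{equation}
This is a projection commuting with each $q_i$. From $\|hv-vf\|\leq\eta$ and $f^2=f$ we get $\|h^2v-vf\|\leq2\eta$, so that
\[
\|(h-h^2)^{1/2}v\|^2=\|v^*(h-h^2)v\|\leq3\eta .
\]
Hence
\begin{equation}\label{eq: pv}
\|pv-vf\|\leq\beta .
\end{equation}
For (iv), put $t\coloneqq\|f-f'\|\leq1$ and $h'\coloneqq\sigma(f')$, and let $p'$ be the Halmos dilation of $h'$. Then $x$ commutes with $h'$ and hence with $p'$. Since $\|h-h'\|\leq t$, and $\|a^{1/2}-b^{1/2}\|\leq\|a-b\|^{1/2}$ for positive $a,b$, we have $\|p-p'\|\leq t+\sqrt{3t}\leq3\sqrt t$. This gives (iv).

If $A$ is quasidiagonal and (v) is wanted, we arrange $\|h^2-h\|\leq\eta$ and take instead the spectral projection $p\coloneqq1_{(1/2,1]}(h)$. It commutes with each $q_i$ and satisfies $\|p-h\|\leq2\eta$. This gives (v) and \eqref{eq: pv}. It also gives $\|p-h'\|\leq\delta+t$, and hence (iv).

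In either case, set $z\coloneqq pvf+(1-p)v(1-f)$. Then
\[
v-z=(pv-vf)(1-2f),
\]
so $\|v-z\|\leq\beta$ and the spectrum of $|z|$ lies in $[1-\beta,1+\beta]$. Thus $w\coloneqq z|z|^{-1}$ is an isometry with $\|w-v\|\leq2\beta$, which proves (i). We have $pz=zf$ and $q_iz=zq_i$. It follows that $z^*z$ commutes with $f$ and the $q_i$, which proves (ii). Finally, $\|\sigma(y)w-wy\|\leq\eta+4\beta\leq\delta$ for $y\in Y$.
\end{proof}

Iterating the lemma produces the chain, together with a representation of $B$ by multipliers of $A\otimes\K$. Part (iii) below is needed only in Section~\ref{sect: flow}, and elsewhere one may take $I=0$. Given a commuting chain, we always write
\[
P_n\coloneqq p_1p_2\cdots p_n .
\]

\begin{proposition}\label{prop: dilation}
Let $A$ be a unital separable nuclear $\Cstar$-algebra and $I\subset A$ a closed ideal. There are
\begin{itemize}
\item a commuting chain $(p_n)_n$ in $B$,
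\item a $\Cstar$-algebra $D\cong A\otimes\K$ with a closed ideal $D_I\cong I\otimes\K$,
\item an approximate unit of projections $R_0\leq R_1\leq\cdots$ for $D$ with $R_0DR_0\cong A$, and
\item a unital $^*$-homomorphism $\pi\colon B\to\Mult(D)$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item Each $\pi(p_i)$ commutes with each $R_m$. Moreover $\pi(p_1)R_0=R_0$, and $\pi(p_{m+2})R_{m+1}=R_m$ for all $m\geq0$.
\item For each $y\in D$ there is a sequence $(x_n)_n$ in $B$ with $\|x_n\|\leq\|y\|$ and $\pi(x_n)R_{n-1}\to y$.
\item There are positive contractions $c_n\in B$ such that, for all $x\in B$, $z\in D_I$ and $y\in D$,
\[
\|[c_n,x]\|\to0,\qquad\|\pi(c_n)z\|\to0,\qquad\dist\big((1-\pi(c_n))y,D_I\big)\to0.
\]
\end{enumerate}
If $A$ is quasidiagonal, one can also arrange
\begin{enumerate}[resume]
\item $\lim_n\|xP_n\|\leq\|\pi(x)R_0\|$ for all $x\in B$.
\end{enumerate}
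\end{proposition}

\begin{proof}
Write $B$ as an infinite tensor product of nontrivial matrix algebras. By grouping consecutive factors, we may write $B=\bigotimes_{n\geq1}\M_{d_n}$, where each $d_n$ is chosen at the $n$th step below and may be taken as large as we like. Set $\delta_n\coloneqq4^{-n}$, $H_0\coloneqq\C$, $H_n\coloneqq H_{n-1}\otimes\C^{d_n}$, and
\[
B_n\coloneqq\Bd(H_n)\subset B,\qquad E_n\coloneqq H_n\otimes A,\qquad D_n\coloneqq B_n\otimes A .
\]
We construct isometries $w_n\colon E_{n-1}\to E_n$ and projections $p_n\in B_n$. We regard $D_{n-1}$ as a corner of $D_n$ via $y\mapsto w_nyw_n^*$. This embedding carries $B_{n-1}\otimes I$ into $B_n\otimes I$. Once $D_k$ is defined, fix a dense sequence $(y_{k,l})_l$ in its unit ball and a dense sequence $(z_{k,l})_l$ in $B_k\otimes I$.

Set $f_0\coloneqq1\in D_0$. Suppose we have commuting projections $p_1,\dots,p_{n-1}\in B_{n-1}$ and a projection $f_{n-1}\in D_{n-1}$ commuting with them. Choose a positive contraction $u_n\in I$ such that, in $D_{n-1}$,
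\begin{equation}\label{eq: un}
\|(1\otimes(1-u_n))z_{k,l}\|\leq\delta_n\quad\text{for }k,l<n .
\end{equation}
Apply Lemma~\ref{lem: step} to $H_{n-1}$, $f_{n-1}$, $p_1,\dots,p_{n-1}$, $\delta_n$, and
\[
Y_n\coloneqq\{y_{k,l}\mid k,l<n\}\cup\{1\otimes(1-u_n)\}\subset D_{n-1}.
\]
This gives $d_n$, $\sigma_n$, $v_n$, $w_n$ and $p_n$. Put $f_n\coloneqq w_nw_n^*$. By Lemma~\ref{lem: step}(ii), the projections $p_1,\dots,p_n$ commute, and each $p_if_n$ is self-adjoint, so they commute with $f_n$. Hence the induction continues.

For $n\geq2$, the projection $f_{n-1}$ is within $2\delta_{n-1}$ of $v_{n-1}v_{n-1}^*$, which commutes with $B_{n-2}$. So Lemma~\ref{lem: step}(iv) gives
\[
\|[p_n,x]\|\leq2^{5-n}\|x\|\quad\text{for }x\in B_{n-2},
\]
and $(p_n)_n$ is a commuting chain.

Let $E\coloneqq\varinjlim(E_n,w_n)$, and let $D\coloneqq\varinjlim D_n$ be the algebra of compact operators on $E$. Let $R_n$ be the unit of $D_n$, and let $D_I$ be the closure of $\bigcup_nB_n\otimes I$, which is the algebra of compact operators on $\overline{EI}$. Then $R_0DR_0=D_0=A$, and $f_n=R_{n-1}$ for $n\geq1$. We have
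\[
E\cong A\oplus\bigoplus_{n\geq1}(1-f_n)E_n .
\]
Since $\|f_n-v_nv_n^*\|<1$, these two projections are unitarily equivalent. As the last entry of $v_n$ vanishes, $(1-f_n)E_n$ has a direct summand isomorphic to $A$. By Kasparov's stabilization theorem, $E\cong\ell^2(A)$. Hence $D\cong A\otimes\K$ and $D_I\cong I\otimes\K$.

Next we define $\pi$. Let $\pi_n\colon B_n\to D_n\subset D$ be the $^*$-homomorphism $x\mapsto x\otimes1$. An element $x\in B_{n-1}$ intertwines $v_n$ exactly, so $\|xw_n-w_nx\|\leq2\delta_n\|x\|$. In other words,
\[
\|(\pi_n(x)-\pi_{n-1}(x))R_{n-1}\|\leq2\delta_n\|x\|.
\]
Applying this to $x$ and $x^*$, we see that for $x\in\bigcup_kB_k$ the bounded sequence $(\pi_n(x))_n$ converges strictly. The limit extends to a unital $^*$-homomorphism $\pi\colon B\to\Mult(D)$, and
\[
\|\pi(x)R_n-\pi_n(x)\|\leq2\sum_{m>n}\delta_m\|x\|\leq\delta_n\|x\|\quad\text{for }x\in B_n.
\]
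Together with Lemma~\ref{lem: step}(iii), this yields
\begin{equation}\label{eq: recover}
\|\pi(\sigma_n(y))R_{n-1}-y\|\leq2\delta_n\quad\text{for }y\in Y_n .
\end{equation}

(i): Since $p_iw_m=w_mp_i$ for $m>i$, we have $\pi(p_i)R_m=\pi_m(p_i)$ for $m\geq i$. The relation $p_iw_i=w_if_{i-1}$ then gives $\pi(p_i)R_{i-1}=f_{i-1}$. This is $R_{i-2}$ for $i\geq2$ and $R_0$ for $i=1$. Consequently $\pi(p_i)R_m=R_m$ for $m\leq i-2$. In all cases $\pi(p_i)R_m$ is self-adjoint, so the two projections commute.

(ii): Put $x_n\coloneqq\sigma_n(R_{n-1}yR_{n-1})$. The maps $y\mapsto\pi(x_n)R_{n-1}$ are linear contractions on $D$. By \eqref{eq: recover} they converge to the identity at every $y_{k,l}$, and hence everywhere.

(iii): Put $c_n\coloneqq\sigma_n(1\otimes(1-u_n))$. This element lies in the $n$th tensor factor of $B$, so it commutes with $B_{n-1}$. By \eqref{eq: recover} and \eqref{eq: un}, $\|\pi(c_n)z_{k,l}\|\to0$ for all $k,l$. Also by \eqref{eq: recover}, $(1-\pi(c_n))R_{n-1}$ is within $2\delta_n$ of $1\otimes u_n\in D_I$. The three claims follow by density.

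(iv): Suppose Lemma~\ref{lem: step}(v) was arranged at every step. Let $n\geq2$ and $x\in B_{n-1}$. By (i),
\[
\pi_{n-1}(P_{n-1})f_{n-1}=\pi(P_{n-1})R_{n-2}=R_0 .
\]
So $xP_n=xP_{n-1}p_n$ is within $\delta_n\|x\|$ of
\[
xP_{n-1}\sigma_n(f_{n-1})=\sigma_n\big(\pi_{n-1}(x)R_0\big).
\]
Thus $\|xP_n\|\leq\|\pi_{n-1}(x)R_0\|+\delta_n\|x\|$. Letting $n\to\infty$ proves (iv) for $x\in\bigcup_kB_k$, and the general case follows by density.
\end{proof}

\section{Commuting chains and nuclearity}\label{sect: compact}

In this section $G$ is an infinite compact metrizable abelian group. Its dual is infinite, so we can inductively choose characters $\chi_n$ of $G$ such that
\[
\chi_n\notin\Big\{\prod_{i<n}\chi_i^{k_i}\ \Big|\ k_i\in\{-1,0,1\}\Big\}.
\]
Then the characters $\chi_S\coloneqq\prod_{i\in S}\chi_i$, for finite $S\subset\N$, are pairwise distinct. For $G=\T$ we take $\chi_n(z)=z^{2^n}$.

Given a commuting chain $(p_n)_n$ in $B$, define unitary representations $U_n$ of $G$ in $B$ by
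\[
U_n(g)\coloneqq\prod_{i\leq n}\big(p_i+\chi_i(g)(1-p_i)\big)=\sum_{S\subset\{1,\dots,n\}}\chi_S(g)\,q_{S,n},
\]
where $q_{S,n}\coloneqq\prod_{i\in S}(1-p_i)\prod_{i\leq n,\,i\notin S}p_i$.

\begin{lemma}\label{lem: action}
For each $x\in B$, the limit $\gamma_g(x)\coloneqq\lim_nU_n(g)xU_n(g)^*$ exists uniformly in $g\in G$. It defines an action of $G$ on $B$ with
\[
B^\gamma=B\cap\{p_n\mid n\geq1\}'.
\]
\end{lemma}

\begin{proof}
We have $\|\Ad U_n(g)(x)-\Ad U_{n-1}(g)(x)\|\leq2\|[p_n,x]\|$. This gives uniform convergence on a dense subset of $B$, and hence on all of $B$. The group law and continuity in $g$ pass to the limit.

An element commuting with every $p_n$ is clearly fixed. Conversely, let $x\in B^\gamma$. As the $\chi_S$ are distinct,
\[
x=\int_G\gamma_g(x)\,dg=\lim_n\int_GU_n(g)xU_n(g)^*\,dg=\lim_n\sum_{S\subset\{1,\dots,n\}}q_{S,n}\,x\,q_{S,n}.
\]
The $n$th term commutes with $p_1,\dots,p_n$, so $x$ commutes with every $p_i$.
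\end{proof}

Now we show that the representation from Proposition~\ref{prop: dilation} is covariant, and that its spectral projections lie in $D$.

\begin{lemma}\label{lem: covariant}
Take the data of Proposition~\ref{prop: dilation}, and let $\gamma$ be the action from Lemma~\ref{lem: action}. There are mutually orthogonal projections $Q_S\in D$, indexed by the finite sets $S\subset\N$, such that
\begin{equation}\label{eq: QS}
Q_\emptyset=R_0\qquad\text{and}\qquad R_m=\sum_{S\subset\{1,\dots,m+1\}}Q_S\quad\text{for }m\geq0,
\end{equation}
and the strictly convergent sum $U(g)\coloneqq\sum_S\chi_S(g)Q_S$ defines a strictly continuous unitary representation with $U(g)\pi(x)U(g)^*=\pi(\gamma_g(x))$ for all $x\in B$.
\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,m+1\}$, put $Q_S\coloneqq\pi(q_{S,m+1})R_m$. By Proposition~\ref{prop: dilation}(i) this is a projection. It does not depend on $m$, because
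\[
\pi(q_{S,m+2})R_{m+1}=\pi(q_{S,m+1})\pi(p_{m+2})R_{m+1}=\pi(q_{S,m+1})R_m .
\]
Orthogonality and \eqref{eq: QS} follow, and so $U$ is a strictly continuous unitary representation. For $n>m$ we have $\pi(U_n(g))R_m=U(g)R_m$. Thus $\pi(U_n(g))\to U(g)$ strictly for each $g$, which gives covariance.
\end{proof}

\begin{theorem}\label{thm: compact}
The following are equivalent for a unital separable $\Cstar$-algebra $A$.
\begin{enumerate}
\item $A$ is nuclear.
\item $A$ is a quotient of $B^\gamma$ for some action $\gamma$ of $G$ on $B$.
\item $A\otimes\K$ is a quotient of $B\rtimes_\gamma G$ for some action $\gamma$ of $G$ on $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
For any action, $B\rtimes_\gamma G$ is nuclear, and so is $B^\gamma$, being the range of a conditional expectation on $B$. Nuclearity passes to quotients and is invariant under stable isomorphism. So each of (ii) and (iii) implies (i).

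Suppose $A$ is nuclear, and take $\gamma$, $\pi$ and $U$ from Proposition~\ref{prop: dilation} and Lemma~\ref{lem: covariant}. As the $\chi_S$ are distinct, the integrated form of $U$ maps $\Cstar(G)$ onto the closed span of the $Q_S$. The image of $\pi\rtimes U\colon B\rtimes_\gamma G\to\Mult(D)$ is therefore the closed span of the elements $\pi(x)Q_S$, which lies in $D$. By \eqref{eq: QS} this image contains every $\pi(x)R_m$, so it is all of $D$ by Proposition~\ref{prop: dilation}(ii). This proves (iii).

Since $R_0=\int_GU(g)\,dg$, it commutes with $\pi(B^\gamma)$, and
\begin{equation}\label{eq: Psi}
\Psi\colon B^\gamma\to R_0DR_0\cong A,\qquad\Psi(x)\coloneqq\pi(x)R_0,
\end{equation}
is a $^*$-homomorphism. For any $x\in B$, covariance gives
\[
R_0\pi(x)R_0=\Psi\Big(\int_G\gamma_g(x)\,dg\Big).
\]
These elements are dense in $R_0DR_0$ by Proposition~\ref{prop: dilation}(ii). So $\Psi$ is surjective, which proves (ii).
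\end{proof}

In the quasidiagonal case we can identify the kernel of $\Psi$. For a commuting chain, write $C\coloneqq B\cap\{p_n\mid n\geq1\}'$, and let $J\subset C$ be the closed ideal generated by the $1-p_n$. The projections $1-P_n$ are central in $C$ and form an approximate unit for $J$. Hence
\begin{equation}\label{eq: quotient norm}
\|x+J\|=\lim_n\|xP_n\|\quad\text{for }x\in C.
\end{equation}

\begin{theorem}\label{thm: NF}
A unital separable $\Cstar$-algebra is nuclear and quasidiagonal if and only if it is isomorphic to the ground algebra of a commuting chain in $B$.
\end{theorem}

\begin{proof}
Let $A$ be nuclear and quasidiagonal, and choose the chain so that Proposition~\ref{prop: dilation}(iv) holds. By Lemma~\ref{lem: action}, $C=B^\gamma$. The surjection $\Psi$ from \eqref{eq: Psi} sends each $p_n$ to the unit, so it vanishes on $J$. By (iv) and \eqref{eq: quotient norm}, $\|x+J\|\leq\|\Psi(x)\|$ for all $x\in C$. Hence $\Psi$ induces an isomorphism $C/J\cong A$.

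Conversely, take any commuting chain in $B$. By Lemma~\ref{lem: action} and Theorem~\ref{thm: compact}, $C/J$ is nuclear. The Choi--Effros lifting theorem gives a c.p.c.\ section $s\colon C/J\to C$. By \eqref{eq: quotient norm}, the c.p.c.\ maps $a\mapsto s(a)P_n$ from $C/J$ to $B$ are asymptotically multiplicative and asymptotically isometric. Composing them with conditional expectations onto sufficiently large matrix subalgebras of $B$ shows that $C/J$ is quasidiagonal.
\end{proof}

For the next result, recall that the class of separable nuclear $\Cstar$-algebras satisfying the UCT is closed under suspension, desuspension, direct summands and countable direct sums, and has the two-out-of-three property for extensions \cite{RS87}, \cite[Sections 22--23]{Bla98}.

\begin{corollary}\label{cor: UCT}
All separable nuclear $\Cstar$-algebras satisfy the UCT if and only if $B^\gamma$ satisfies the UCT for every action $\gamma$ of $G$ on $B$.
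\end{corollary}

\begin{proof}
The forward implication holds because $B^\gamma$ is separable and nuclear. For the converse, let $A_0$ be separable and nuclear, and let $A$ be the unitization of $C_0(\R)\otimes A_0$. Then $A$ is nuclear, and it is quasidiagonal by \cite{Voi91}. By Theorem~\ref{thm: NF} and Lemma~\ref{lem: action}, $A\cong C/J$ with $C=B^\gamma$, and $C$ satisfies the UCT by assumption. With $P_0\coloneqq1$, we have
\[
J=\bigoplus_{n\geq1}(P_{n-1}-P_n)C,
\]
and each term is a direct summand of $C$. So $J$ satisfies the UCT. Hence so do $A$, $C_0(\R)\otimes A_0$ and $A_0$.
\end{proof}

\begin{remarks}\label{rmk: sharp}
(i) Theorem~\ref{thm: compact} fails for every finite group. The fixed point algebra is then a finite direct sum of simple $\Cstar$-algebras \cite{Rie80}, each of which inherits a trace from $B$. So it does not have $\mathcal O_2$ as a quotient.

(ii) The projections $p_n$ generate the same unital $\Cstar$-algebra as $\sum_n3^{-n}p_n$. Thus every unital separable nuclear $\Cstar$-algebra is a quotient of the relative commutant of a single self-adjoint element of $B$.

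(iii) Take $A=\mathcal O_2\oplus C([0,1]^\N)$. We get a circle action on $\CAR$ whose fixed point algebra has infinite stable rank, real rank and nuclear dimension, since none of these increases in quotients.
\end{remarks}

\section{A flow from a commuting chain}\label{sect: flow}

A crossed product of $B$ by a compact group has an approximate unit of projections, and so do its quotients. To reach stably projectionless algebras we must therefore give up periodicity. We start from the periodic flow for the unitization, and add terms to its generator which send the energy to infinity on the scalar quotient.

\begin{theorem}\label{thm: flow}
A separable $\Cstar$-algebra $I$ is nuclear if and only if there is a flow $\alpha$ on $B$ such that $I\otimes\K$ is a quotient of $B\rtimes_\alpha\R$.
\end{theorem}

\begin{proof}
The condition implies nuclearity, as in Theorem~\ref{thm: compact}. So let $I$ be nuclear, and let $A$ be obtained from $I$ by adjoining a unit. Take the data of Proposition~\ref{prop: dilation} for $I\subset A$. Apply Lemma~\ref{lem: covariant} with $G=\T$ and $\chi_n(z)=z^{2^n}$, and put
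\[
\alpha^0_t\coloneqq\gamma_{e^{it}},\qquad V^0_t\coloneqq U(e^{it}).
\]
Represent $D$ faithfully and nondegenerately on a Hilbert space. Then $V^0_t=e^{itL_0}$, where $L_0=\sum_S\big(\sum_{n\in S}2^n\big)Q_S$. By \eqref{eq: QS},
\begin{equation}\label{eq: L0}
L_0\geq2^{m+2}(1-R_m)\ \text{ for all }m,\qquad\text{and}\qquad(1+L_0)^{-1}\in D .
\end{equation}

We first construct the flow. For indices $n_1<n_2<\cdots$, let $\alpha^j$ and $V^j$ be the perturbations of $\alpha^{j-1}$ and $V^{j-1}$ by $c_{n_j}$, as in Section~\ref{sect: prelim}. Then $V^j$ is a strictly continuous unitary group in $\Mult(D)$ with generator
\[
L_j\coloneqq L_0+\pi(c_{n_1}+\dots+c_{n_j})\geq0 .
\]
Fix dense sequences $(x_l)_l$ in $B$ and $(z_l)_l$ in $D_I$. The sets
\[
\{\alpha^{j-1}_s(x_l)\mid l\leq j,\ |s|\leq j\}\subset B\quad\text{and}\quad\{V^{j-1}_sz_l\mid l\leq j,\ |s|\leq j\}\subset D_I
\]
are norm compact, and the limits in Proposition~\ref{prop: dilation}(iii) are uniform on compact sets. So by \eqref{eq: Duhamel} we can choose $n_j$ inductively such that, for $l\leq j$ and $|t|\leq j$,
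\[
\|\alpha^j_t(x_l)-\alpha^{j-1}_t(x_l)\|\leq2^{-j}\qquad\text{and}\qquad\|(V^j_t-V^{j-1}_t)z_l\|\leq2^{-j}.
\]
Then $\alpha^j_t$ converges in point-norm to a flow $\alpha_t$ on $B$, locally uniformly in $t$. Since $(V_t^j)^*=V^j_{-t}$, the image of $V^j_t$ in $\Mult(D_I)$ converges strictly, again locally uniformly in $t$, to a strictly continuous unitary group $V_t$. Writing $\pi$ also for the induced map $B\to\Mult(D_I)$, the pair $(\pi,V)$ is covariant for $\alpha$. We will show that
\[
\pi\rtimes V\colon B\rtimes_\alpha\R\to\Mult(D_I)
\]
has image $D_I\cong I\otimes\K$.

Let $\rho\colon C_0(\R)\cong\Cstar(\R)\to\Mult(D_I)$ be the integrated form of $V$, which is nondegenerate. For $g\in C_0(\R)$, the element $\rho(g)$ is the strict limit in $\Mult(D_I)$ of the $g(L_j)$. Indeed, this holds when $g$ is the Fourier transform of an integrable function, and such $g$ are dense. Since every $L_j$ is positive, $\rho$ factors through $C_0([0,\infty))$. Hence $\rho(C_0(\R))=\Cstar(r)$, where $r$ is the strict limit of
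\[
r_j\coloneqq(1+L_j)^{-1}.
\]
The $r_j$ decrease, so $r_j\in D$ by \eqref{eq: L0}, and $0\leq r\leq r_j$ in $\Mult(D_I)$.

We claim that $r\in D_I$. Fix an integer $N\geq1$, and choose $m$ with $2^{m+2}\geq N$. Let a bar denote the image under $\Mult(D)\to\Mult(D/D_I)$. By Proposition~\ref{prop: dilation}(iii), there is a sum $s$ of $N$ terms $\pi(c_{n_l})$, with distinct $l$, such that $\|(\bar s-N)\bar R_m\|\leq1/3$. Decomposing $\bar s$ into four corners with respect to $\bar R_m$, we see that $\bar s-N\bar R_m$ is within $1$ of the positive element $(1-\bar R_m)\bar s(1-\bar R_m)$. Therefore
\[
1+N(1-\bar R_m)+\bar s\geq N .
\]
For large $j$, \eqref{eq: L0} gives $L_j\geq N(1-R_m)+s$, and so $r_j\leq\big(1+N(1-R_m)+s\big)^{-1}$. It follows that $\dist(r_j,D_I)=\|\bar r_j\|\leq1/N$. As $0\leq r\leq r_j$, the image of $r$ in $\Mult(D_I)/D_I$ has norm at most $1/N$. Since $N$ was arbitrary, this proves the claim.

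The image of $\pi\rtimes V$ is the closed span of $\pi(B)\Cstar(r)$, so it is contained in $D_I$. Conversely, let $y\in D_I$, and take $(x_n)_n$ from Proposition~\ref{prop: dilation}(ii). Since $r\in D$,
\[
\pi(x_n)r=\pi(x_n)R_{n-1}r+\pi(x_n)(1-R_{n-1})r\longrightarrow yr .
\]
So the image contains $D_Ir$. This set is dense in $D_I$, because $\rho$ is nondegenerate and its range is $\Cstar(r)$.
\end{proof}

\begin{corollary}\label{cor: elementary}
The separable nuclear $\Cstar$-algebras form the smallest class of separable $\Cstar$-algebras which contains $\C$ and is closed under stable isomorphism, countable inductive limits, crossed products by $\R$, and quotients.
\end{corollary}

\begin{proof}
All four operations preserve nuclearity. A class closed under them which contains $\C$ contains the matrix algebras, hence $\CAR$, and hence every $\CAR\rtimes_\alpha\R$. Now apply Theorem~\ref{thm: flow}.
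\end{proof}

\section{Commuting chains for amenable group $\Cstar$-algebras}\label{sect: groups}

Theorems~\ref{thm: compact} and~\ref{thm: flow} do not require the approximations to be approximately multiplicative. We illustrate this with the F{\o}lner approximations of an amenable group. These are not approximately multiplicative once the group has an element of infinite order \cite[Section 5]{Cou23}.

Let $\Lambda$ be a countable amenable group and $A=\Cstar_r(\Lambda)$. For a nonempty finite set $F\subset\Lambda$, let $\sigma_F\colon A\to\Bd(\ell^2(F))$ be the compression, and put
\[
v_F\coloneqq|F|^{-1/2}\sum_{g\in F}e_g\otimes\lambda_{g^{-1}}\in\ell^2(F)\otimes A .
\]
Then $v_F^*v_F=1$, and for $s\in\Lambda$,
\[
v_F\lambda_s-\sigma_F(\lambda_s)v_F=|F|^{-1/2}\sum_{g\in F\setminus sF}e_g\otimes\lambda_{g^{-1}s}.
\]
This has norm $(|F\setminus sF|/|F|)^{1/2}$. By linearity and density, the pairs $(\sigma_F,v_F)$ satisfy the first conclusion of Lemma~\ref{lem: column} for all $F$ far enough along a F{\o}lner sequence.

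We may therefore run Proposition~\ref{prop: dilation} along a sufficiently sparse subsequence $(F_n)_n$, using the dilation \eqref{eq: Halmos} at every step. By the estimate in the proof of Lemma~\ref{lem: step}(iv), the projection $p_{n+1}$ is then within $3(2\cdot4^{-n})^{1/2}$ of the Halmos dilation of
\[
\frac1{|F_n|}\sum_{g,h\in F_n}e_{g,h}\otimes\sigma_{F_{n+1}}(\lambda_{g^{-1}h})\in\Bd(\ell^2(F_n))\otimes\Bd(\ell^2(F_{n+1})).
\]
So, up to summable corrections, the terms of the Hamiltonian are nearest neighbour interactions which can be read off from the F{\o}lner sets. The fixed point algebra of the resulting periodic flow on $\CAR$ has $\Cstar_r(\Lambda)$ as a quotient.

\end{document}
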